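\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Magnetization of random-field $O(N)$ models]{Magnetization of
random-field $O(N)$ models at the Imry--Ma rate in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $O(N)$ spin model on $\Z^d$, $N\geq2$, in an isotropic Gaussian
random field of strength $\eps$. We bound all moments of the quenched
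magnetization of a cube of side $L$, at every temperature and for every
$\eps>0$.

For $d=2$ the bound is $L$ times a power of $\log L$, and the exponent of $L$
is optimal. Hence correlations cannot decay like $|x|^{-\alpha}$ with
$\alpha<2$, however weak the disorder, and the magnetization in a small uniform
field $h$ is $h^{1+o(1)}$.

For $d=3$ and $\eps\leq1$ the bound is a constant times $L^{5/2}/\eps$, as the
Imry--Ma argument suggests. This forces $\alpha\geq1$. The value $1$ is the
variational prediction for the exponent of the Bragg glass.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
Fix $N\geq2$ and a finite set $\Lambda\subset\Z^d$. A configuration assigns a
unit vector $\sigma_x\in\R^N$ to each $x\in\Lambda$, and has energy
\begin{equation}\label{ham}
H(\sigma):=-\sum_{\{x,x'\}}J_{xx'}\,\sigma_x\cdot\sigma_{x'}
-\sum_{x\in\Lambda}(\eps\eta_x+h_x)\cdot\sigma_x .
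\end{equation}
The first sum is over the nearest-neighbor edges that meet $\Lambda$, and
$|J_{xx'}|\leq1$. The spins outside $\Lambda$ are set equal to a boundary
condition $\tau$. We also allow free boundary conditions, and periodic ones when
$\Lambda$ is a cube. The \textit{random field} $\eta=(\eta_x)_{x\in\Lambda}$ is
a standard Gaussian element of $\Omega:=(\R^N)^\Lambda$, and $\eps>0$. Unless we
say otherwise, $J$, $\tau$ and the external field $h\in\Omega$ do not depend on
$\eta$. For $J\equiv1$, the cases $N=2$ and $N=3$ are the random-field XY and
Heisenberg ferromagnets.

The Gibbs measure at inverse temperature $\beta\in(0,\infty)$ has density
$\mathrm{e}^{-\beta H}/Z(\eta)$ with respect to the product of uniform measures.
We denote its expectation and variance by $\langle\cdot\rangle$ and $\Var$. The
symbols $\E$ and $\|\cdot\|_p$ stand for the expectation and the $L^p$ norm with
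respect to $\eta$ and any auxiliary random variables.

A \textit{cube of side $L$} is a translate of $\{0,\ldots,L-1\}^d$. Given a cube
$Q\subset\Lambda$, let $Q^\circ$ be the set of its sites whose $2d$ neighbors in
$\Z^d$ all lie in $Q$. For deterministic weights $a\in[-1,1]^Q$, put
$$M_Q^a:=\sum_{x\in Q}a_x\,\sigma_x\cdot e_1,$$
and write $M_Q$ when $a\equiv1$. Here $e_1$ is the first basis vector of $\R^N$.
Since $h$ and $\tau$ can be rotated, any other unit vector could take its place.
Throughout,
$$\kappa:=\max(1,1/\eps),$$
and $C$ is an absolute constant that may change from line to line.

\subsection{Quasi-long-range order}
Turning the spins in a cube of side $L$ costs an energy of order $L^{d-2}$. If
the cube has magnetization $\mu$ per site, then aligning it with the random field
gains about $\eps\mu L^{d/2}$. This comparison, due to Imry and Ma \cite{IM},
suggests that
\begin{equation}\label{imrate}
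\mu\lesssim\eps^{-1}L^{-(4-d)/2}.
\end{equation}
We call (\ref{imrate}) the \textit{Imry--Ma rate}.

The absence of long-range order leaves room for \textit{quasi-long-range order},
in which $\E\langle\sigma_0\cdot\sigma_x\rangle$ decays like $|x|^{-\alpha}$.
Without disorder, the planar XY model has a power-law lower bound with small
$\alpha$ at low temperature \cite{FS}. Any random field is expected to destroy
this phase, and ultimately to produce exponential decay \cite{GH,LDG}.

In dimension three, the weakly disordered XY model has been predicted to have a
quasi-ordered phase, the \textit{Bragg glass}. The Gaussian variational method
gives $\alpha=4-d$ for it, and the one-loop functional renormalization group gives
$\alpha=\frac{\pi^2}{9}(4-d)$; see \cite{GLD}. The existence of this phase is
disputed \cite{TT}. In both dimensions, (\ref{imrate}) corresponds to
$\alpha\geq4-d$.

\subsection{Previous results on random fields and continuous symmetry}
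Aizenman and Wehr \cite{AW} prove that there is no spontaneous magnetization for
$d\leq4$. Aizenman, Greenblatt and Lebowitz \cite{AGL} extend this to quantum
systems. Neither theorem gives a rate. Feldman \cite{Feldman} excludes
quasi-long-range order for strong random fields, and raises the question for weak
ones. For the planar random-field Ising model, exponential decay is known at all
disorder strengths \cite{AHP,DX}. Those proofs rely on a monotonicity that vector
spins lack.

The work closest to ours is that of Dario, Harel and Peled \cite{DHP}, which gives
two power laws for $d\leq3$. The first bounds $L^{-d}|\E\langle M_Q\rangle|$ at the
Imry--Ma rate, for a deterministic boundary condition. The modulus is outside the
expectation, so this bound does not control the magnetization in a typical field.
Indeed, for $h=0$ and free or periodic boundary conditions,
$\E\langle M_Q\rangle$ vanishes by symmetry in every dimension. Their second bound
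has the modulus, and a supremum over boundary conditions, inside the expectation.
For $h=0$ and a cube $\Lambda$ of side $L$, it reads
\begin{equation}\label{dhp}
\E\Big[\sup_\tau L^{-d}|\langle M_\Lambda\rangle^\tau|\Big]
=O\Big(L^{-\frac{4-d}{2(8-d)}}\Big).
\end{equation}
This exponent is $1/6$ for $d=2$ and $1/10$ for $d=3$. The exponents in
(\ref{imrate}) are $1$ and $1/2$.

\subsection{Our results}
We prove (\ref{imrate}) for the quenched magnetization, in every moment, with no
loss when $d=3$ and with a logarithmic loss when $d=2$. In the next two theorems,
$Q\subset\Lambda$ is any cube of side $L\geq2$, the weights $a\in[-1,1]^Q$ are
arbitrary, and the only assumption on the external field is
\begin{equation}\label{smallh}
\sum_{x\in Q^\circ}|h_x|^2\leq\eps^2.
\end{equation}

\begin{theorem}\label{thm3}
Let $d=3$. For all $N\geq2$, $\beta,\eps>0$ and $p\geq2$,
$$\|\langle M_Q^a\rangle\|_p\leq Cp^4\kappa\,L^{5/2}.$$
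\end{theorem}

\begin{theorem}\label{thm2}
Let $d=2$. For all $N\geq2$, $\beta,\eps>0$ and $p\geq2$,
$$\|\langle M_Q^a\rangle\|_p\leq Cp^{18}\kappa\,L(\log L)^{13}.$$
\end{theorem}

Put $\Delta_2(L):=L(\log L)^{13}$ and $\Delta_3(L):=L^{5/2}$. In the corollaries
below, $d\in\{2,3\}$, and $c>0$ depends only on $\beta$, $\eps$ and $N$.

\begin{corollary}[Correlations and susceptibility]\label{corcorr}
Let $h=0$. For every cube $Q\subset\Lambda$ of side $L\geq2$,
$$cL^d\leq\E\big[\langle M_Q\rangle^2\big]\leq
\sum_{x,x'\in Q}\E\langle\sigma_x\cdot\sigma_{x'}\rangle
\leq CN(1+\beta^{-1})\kappa^2\Delta_d(L)^2 ,$$
and the susceptibility $\beta L^{-d}\,\E\Var(M_Q)$ is at most
$C\kappa^2L^{-d/2}\Delta_d(L)$.
\end{corollary}

In the plane, the mean square magnetization is therefore $L^{2+o(1)}$, as it is
for independent spins. Moreover, let $G(x-x')$ be any translation-invariant
infinite-volume limit of $\E\langle\sigma_x\cdot\sigma_{x'}\rangle$. If
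$\liminf_{|x|\to\infty}|x|^\alpha G(x)>0$, then summing over $Q\times Q$ shows that
$$\alpha\geq2\quad\mbox{for }d=2,\qquad\alpha\geq1\quad\mbox{for }d=3.$$

\begin{corollary}[Response to a uniform field]\label{corfield}
Let $h_x=he_1$ for all $x$, where $0<h\leq1/(8\kappa)$, and let $\Lambda$ be a cube
of side $L\geq(\kappa h)^{-2/d}$. Then
$$L^{-d}\,\E|\langle M_\Lambda\rangle|\leq
\begin{cases}C\kappa^2h\,(\log(1/h))^{13}&\mbox{if }d=2,\\
C\kappa^{4/3}h^{1/3}&\mbox{if }d=3.\end{cases}$$
For free or periodic boundary conditions,
$L^{-d}\,\E\langle M_\Lambda\rangle\geq ch$.
\end{corollary}

We also improve the exponents in (\ref{dhp}), where $\tau$ may depend on $\eta$.

\begin{corollary}[Arbitrary boundary conditions]\label{corunif}
Let $h=0$, and let $\Lambda$ be a cube of side $L\geq2$. Then
$$\E\Big[\sup_\tau L^{-d}|\langle M_\Lambda\rangle^\tau|\Big]\leq
\begin{cases}C\kappa L^{-1/2}(\log L)^{13}&\mbox{if }d=2,\\
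C\kappa L^{-1/4}&\mbox{if }d=3.\end{cases}$$
\end{corollary}

Theorems \ref{thm3} and \ref{thm2} also hold for ground states and for the quantum
Heisenberg model; see Remark \ref{remext}. We do not prove exponential decay for
$d=2$, and we do not claim that the exponent for $d=3$ is optimal.

The proofs show that the magnetizations of separated blocks cancel as if they
carried independent signs. To flip the sign of a block, we rotate the spins and the
field together by the angle $\pi$ there. This preserves the law of the field, but
the rotated state need not be close to the Gibbs state of the rotated field. Our
main new step, Lemmas \ref{transfer} and \ref{packing}, shows that it is nearly
optimal for a fraction of the rotations, and that the inverse of this fraction has
bounded mean. We then control all nearly optimal states at once by tilting the
variance of the field along the block averages.

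Several ingredients are borrowed. Slow joint rotations of the spins and the field
are used in \cite{AW,DHP}. Tilting the disorder on blocks, linearly or
quadratically, and paying for the tilt with H\"older's inequality is a standard
device for disordered polymers and walks \cite{GLT,Lacoin,YZ}. We also use Minty's
parametrization of monotone maps \cite{Minty}, the Caro--Wei bound for independent
sets \cite{AS}, a Gaussian interpolation in the manner of Maurey and Pisier
\cite{Pisier}, and the contraction principle for Rademacher processes \cite{LT}.

Section \ref{sec3} develops the estimates common to both dimensions and proves
Theorem \ref{thm3}. Its recursion loses a factor at every step, which is harmless
only for $d=3$. Section \ref{sec2} avoids this loss by means of a bilinear estimate,
and proves Theorem \ref{thm2}. The corollaries are derived in Section \ref{seccor},
and Section \ref{secopen} lists some questions.

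\section{The magnetization in dimension three}\label{sec3}

Until Subsection \ref{finish3}, $d$ may be either $2$ or $3$.

\subsection{Reducing to an estimate on interior cubes}
Fix a cube $Q\subset\Lambda$ of side $L\geq2$. Let $r_\theta$ be the rotation of
$\R^N$ by the angle $\theta$ in the plane of the first two coordinates. For
$\varphi:\Z^d\to\R$ vanishing outside $Q^\circ$, define
$$(R_\varphi\eta)_x:=r_{\varphi(x)}\eta_x\qquad\mbox{and}\qquad
\mathcal{D}(\varphi):=\sum_{\{x,x'\}}(\varphi(x)-\varphi(x'))^2,$$
where the sum is over the edges of $\Z^d$. The map $R_\varphi$ is orthogonal on
$\Omega$, so it preserves the law of $\eta$. Also,
$R_\varphi R_{\varphi'}=R_{\varphi+\varphi'}$.

\begin{definition}\label{defreg}
A $C^1$ function $F:\Omega\to\R$, with gradient $m=(m_x)_{x\in\Lambda}$, is
\emph{regular} if $|m_x|\leq1$ for every $x$, and
\begin{equation}\label{reg}
F(R_\varphi(\eta+b))\geq F(\eta)+m(\eta)\cdot b
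+\frac{d}{ds}\Big|_{s=0}F(R_{s\varphi}\eta)-\frac\kappa2\mathcal{D}(\varphi)
\end{equation}
for all $\eta,b\in\Omega$ and all $\varphi$ vanishing outside $Q^\circ$.
\end{definition}

\begin{lemma}\label{isreg}
If $h=0$ on $Q^\circ$, then $F:=(\beta\eps)^{-1}\log Z$ is regular, and
$m_x=\langle\sigma_x\rangle$.
\end{lemma}

\begin{proof}
The formula for $m$ follows by differentiation. Substitute $R_\varphi\sigma$ for
$\sigma$ in the integral defining $Z(R_\varphi(\eta+b))$. The terms of (\ref{ham})
that involve $h$ or the boundary condition do not change. Hence
$$\frac{Z(R_\varphi(\eta+b))}{Z(\eta)}
=\Big\langle\exp\Big\{\beta\eps\,b\cdot\sigma+\beta\sum_{\{x,x'\}}J_{xx'}\,
\sigma_x\cdot\big(r_{\varphi(x')-\varphi(x)}-I\big)\sigma_{x'}\Big\}\Big\rangle.$$
The second derivative of $\theta\mapsto\sigma_x\cdot r_\theta\sigma_{x'}$ has modulus
at most $1$. Jensen's inequality and Taylor's formula thus give (\ref{reg}), with some
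linear functional of $\varphi$ in place of the derivative. The two sides agree at
$(\varphi,b)=(0,0)$, so this functional must be the derivative.
\end{proof}

From now until the end of Section \ref{sec2}, $F$ is any regular function. For a
cube $B$ of side $\ell$, let $3B$ be the concentric cube of side $3\ell$. Call $B$
\textit{interior} if $\ell\in\{1,2,4,\ldots\}$ and $3B\subset Q$. Dyadic subcubes of
an interior cube are interior. A \textit{mode} on $B$ is a unit vector
$\psi\in\Omega$ such that $\psi_x=\pm\ell^{-d/2}e_1$ on $B$, with arbitrary signs,
and $\psi_x=0$ elsewhere. Define
$$X(\ell,p):=\max\big\{\|m\cdot\psi\|_p:\ \psi\mbox{ is a mode on an interior cube of
side }\ell\big\},$$
with $\max\emptyset:=0$. Clearly, $X(\ell,p)\leq\ell^{d/2}$.

\begin{lemma}\label{mode3}
If $d=3$, then $X(\ell,p)\leq Cp^4\kappa\ell$ for all $\ell$ and all $p\geq2$.
\end{lemma}

\begin{lemma}\label{mode2}
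If $d=2$, then $X(\ell,p)\leq Cp^{18}\kappa(\log L)^{12}$ for all $\ell$ and all
$p\geq2$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm3} and \ref{thm2}, given these lemmas]
Suppose first that $h=0$ on $Q^\circ$. By convexity of the norm, we may assume that
$a\in\{-1,1\}^Q$. Consider the maximal interior cubes of the standard dyadic grid.
They are disjoint, and they cover $Q^\circ$. The parent of such a cube is not
interior. So, if the cube has side $\ell$, all its sites are within distance $4\ell$
of $\Z^d\setminus Q$, and there are at most $C(L/\ell)^{d-1}$ cubes of this side.
Therefore,
$$\|\langle M_Q^a\rangle\|_p\leq CL^{d-1}
+C\sum_{\ell=2^j\leq L}(L/\ell)^{d-1}\ell^{d/2}X(\ell,p).$$
Lemmas \ref{mode3} and \ref{mode2} now give the stated bounds.

In general, the part of $h$ that lies in $Q^\circ$ can be absorbed into a shift of
$\eta$. By (\ref{smallh}), this shift has norm at most $1$, so the shifted law has a
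density with second moment at most $\mathrm{e}$. By the Cauchy--Schwarz inequality,
the $L^p$ norm under the shifted law is at most $\mathrm{e}^{1/(2p)}$ times the
$L^{2p}$ norm under the original law.
\end{proof}

\subsection{Rotating the field in separated cubes}\label{rotss}
Call interior cubes $B_1,\ldots,B_k$ of a common side $\ell$ \textit{separated} if
$3B_1,\ldots,3B_k$ are pairwise disjoint. Fix such a family, and let
$$\varphi_i(x):=\big(1-\dist_\infty(x,B_i)/\ell\big)_+ .$$
This function equals $1$ on $B_i$, vanishes outside $(3B_i)^\circ\subset Q^\circ$,
and satisfies $\mathcal{D}(\varphi_i)\leq d3^d\ell^{d-2}$. For $t\in\R^k$, put
$$R_t:=R_{t_1\varphi_1+\cdots+t_k\varphi_k},\qquad
g(\eta):=\nabla_tF(R_t\eta)\big|_{t=0},\qquad K:=81\kappa\ell^{d-2}.$$
Then $\nabla_tF(R_t\eta)=g(R_t\eta)$, and $|g(R_t\eta)|\leq\sum_x|\eta_x|$. No edge
contributes to two of the sums $\mathcal{D}(\varphi_i)$, so (\ref{reg}) yields
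\begin{equation}\label{regt}
F(R_t(\eta+b))\geq F(\eta)+m(\eta)\cdot b+g(\eta)\cdot t-\frac K2|t|^2.
\end{equation}

For $y\geq0$, consider the approximate subdifferential
$$\partial_yF(\eta):=\{z\in\Omega:\ F(\eta+b)\geq F(\eta)+z\cdot b-y
\mbox{ for all }b\in\Omega\}.$$
In the spin model, its elements are the magnetization profiles of states whose free
energy is nearly minimal. Since $F$ is convex and Lipschitz, these sets are nonempty
and uniformly bounded, and $\eta\mapsto\partial_yF(\eta)$ has a closed graph. The
suprema below are therefore upper semicontinuous in $\eta$, hence measurable. We let
$s=(s_1,\ldots,s_k)$ denote a uniform element of $\{-1,1\}^k$, independent of $\eta$.

\begin{lemma}\label{transfer}
Let $y:=70k^3K$. Let $\Phi:\Omega\times\{-1,1\}^k\to[0,\infty)$ be continuous and
$Y:\Omega\to[0,\infty)$ be measurable. Suppose that
\begin{equation}\label{YPhi}
Y(\eta)\leq\Phi\big(R_tm(\eta),(\cos t_i)_{i\leq k}\big)
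\quad\mbox{for all $\eta\in\Omega$ and $t\in\{-\pi,0,\pi\}^k$.}
\end{equation}
Then, for every $p\geq2$,
$$\|Y\|_p\leq2\,\Big\|\sup_{z\in\partial_yF(\eta)}\Phi(z,s)\Big\|_{2p}.$$
\end{lemma}

The proof rests on a packing estimate, which we establish afterwards. Let
$V:=\{0,\pi\}^k$, $\rho:=\pi\sqrt k$ and $\delta:=6k^2\rho K$. Note that $\rho$ is
the diameter of $V$.

\begin{lemma}\label{packing}
Let $\mathcal{N}(\eta)$ be the largest size of a set $V'\subset V$ such that
$|g(R_v\eta)-g(R_{v'}\eta)|>\delta$ for all distinct $v,v'\in V'$. Then
$\E[\mathcal{N}]\leq\mathrm{e}^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{transfer}]
Let $v,v'$ be uniform in $V$, independent of each other and of $\eta$. Put
$t:=v'-v$, $\eta':=R_t\eta$ and $s_i':=\cos t_i$. Given $(v,v')$, the field $\eta'$
is standard Gaussian. Hence $(\eta',s')$ has the law of $(\eta,s)$. Define
$$\mathcal{G}:=\{|g(\eta')-g(\eta)|\leq\delta\}\qquad\mbox{and}\qquad
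w:=\mathbb{P}(\mathcal{G}\,|\,\eta,v).$$

We first show that
\begin{equation}\label{invw}
\E[1/w]\leq\mathrm{e}^2.
\end{equation}
The field $\zeta:=R_{-v}\eta$ is standard Gaussian and independent of $(v,v')$, and
we have $\eta=R_v\zeta$ and $\eta'=R_{v'}\zeta$. Join distinct $v_1,v_2\in V$ by an
edge if $|g(R_{v_1}\zeta)-g(R_{v_2}\zeta)|\leq\delta$. In this graph,
$w=2^{-k}(1+\deg v)$. Thus
$$\E[1/w\,|\,\zeta]=\sum_{v_1\in V}\frac1{1+\deg v_1}\leq\mathcal{N}(\zeta).$$
The last step is the Caro--Wei bound: in a uniformly random ordering of $V$, the
vertices that precede all their neighbors form an independent set, and the sum is the
mean size of this set. Now (\ref{invw}) follows from Lemma \ref{packing}.

Next, apply (\ref{regt}) at $\eta'$, with $(-t,0)$ in place of $(t,b)$, to get
$$F(\eta)\geq F(\eta')-g(\eta')\cdot t-\frac K2|t|^2.$$
Insert this in (\ref{regt}). As $R_t$ is orthogonal and $|t|\leq\rho$, on the event
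$\mathcal{G}$ we obtain
$$F(\eta'+R_tb)\geq F(\eta')+(R_tm(\eta))\cdot(R_tb)-\delta\rho-K\rho^2
\quad\mbox{for all }b\in\Omega.$$
Here $\delta\rho+K\rho^2\leq7\pi^2k^3K\leq y$. So, on $\mathcal{G}$, we have
$R_tm(\eta)\in\partial_yF(\eta')$, and (\ref{YPhi}) gives
$$Y(\eta)\leq Y':=\sup_{z\in\partial_yF(\eta')}\Phi(z,s').$$
Consequently, $\E[Y^{2p}w]=\E[Y^{2p}\mathbf{1}_{\mathcal{G}}]\leq\E[(Y')^{2p}]$. By the
Cauchy--Schwarz inequality and (\ref{invw}),
$$\E[Y^p]\leq\E[Y^{2p}w]^{1/2}\,\E[1/w]^{1/2}\leq\mathrm{e}\,\E[(Y')^{2p}]^{1/2}.$$
This proves the lemma, since $\mathrm{e}^{1/p}\leq2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{packing}]
Let $\lambda:=((k+1)K)^{-1}$, and define $T_\eta:\R^k\to\R^k$ by
$$T_\eta(t):=t+\lambda g(R_t\eta)
=\nabla_t\Big(\frac{|t|^2}2+\lambda F(R_t\eta)\Big).$$
Use (\ref{regt}) with $b=0$, once at $R_t\eta$ and once at $R_{t'}\eta$, and add.
This gives $(g(R_t\eta)-g(R_{t'}\eta))\cdot(t-t')\geq-K|t-t'|^2$, and so
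$$(T_\eta(t)-T_\eta(t'))\cdot(t-t')\geq\frac k{k+1}|t-t'|^2.$$
Thus $T_\eta$ is the gradient of a strongly convex $C^1$ function. It is therefore a
homeomorphism of $\R^k$ onto itself, and its inverse is $(1+1/k)$-Lipschitz.

Write $\mathbb{B}(r)$ for the closed ball of radius $r$ about the origin of $\R^k$,
and let $A:=\mathbb{B}((k+2)\rho)$. For each $v\in V$, the Lipschitz bound shows that
$T_\eta(v)+\mathbb{B}(k\rho)\subset T_\eta(A)$. If $v,v'\in V$ and
$|g(R_v\eta)-g(R_{v'}\eta)|>\delta$, then
$$|T_\eta(v)-T_\eta(v')|>\lambda\delta-\rho\geq3k\rho-\rho\geq2k\rho,$$
and the two corresponding balls are disjoint. Hence
\begin{equation}\label{pack}
\mathcal{N}(\eta)\vol\mathbb{B}(k\rho)\leq\vol T_\eta(A).
\end{equation}

We claim that $\E[\vol T_\eta(A)]\leq\vol A$. Since
$T_\eta(t+t')=t+T_{R_t\eta}(t')$, the law of $\vol T_\eta(t+A)$ does not depend on
$t$. Since $T_\eta$ is injective, any given point belongs to $T_\eta(t+A)$ for a set
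of $t$ of volume $\vol A$. By Fubini's theorem, for every $r>0$,
\begin{align*}
\int_{\mathbb{B}(r)}\vol T_\eta(t+A)\,dt
&\leq\vol A\cdot\vol T_\eta\big(\mathbb{B}(r)+A\big)\\
&\leq\vol A\cdot\vol\mathbb{B}\Big(r+(k+2)\rho+\lambda\sum_x|\eta_x|\Big).
\end{align*}
Take expectations, divide by $\vol\mathbb{B}(r)$, and let $r\to\infty$. The claim
follows by dominated convergence. Together with (\ref{pack}), it gives
$\E[\mathcal{N}]\leq(1+2/k)^k\leq\mathrm{e}^2$.
\end{proof}

\subsection{Tilting the variance of the field}
The next lemma bounds a supremum over nearly optimal states in terms of the gradient
$m$ alone.

\begin{lemma}\label{width}
Let $\xi_1,\ldots,\xi_k\in\Omega$ be orthonormal, let $q\geq2$ and $y\geq0$, and put
$S:=\|(k^{-1}\sum_i(m\cdot\xi_i)^2)^{1/2}\|_{4q}$. Then
$$\Big\|\sup_{z\in\partial_yF(\eta)}
\Big|\frac1{\sqrt k}\sum_{i=1}^ks_i\,z\cdot\xi_i\Big|\Big\|_q\leq C(\sqrt q\,S+y).$$
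\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto the span of the $\xi_i$. Let
$\gamma=\sum_i\gamma_i\xi_i$ be a standard Gaussian vector in this span, independent
of $\eta$. We may take $s_i$ to be the sign of $\gamma_i$. By Jensen's inequality in
the variables $|\gamma_i|$, the quantity to be estimated is at most
$$\sqrt{\frac\pi{2k}}\;\Big\|\sup_{z\in\partial_yF(\eta)}|z\cdot\gamma|\Big\|_q.$$
Let $\theta:=(2k)^{-1/2}$. Every $z\in\partial_yF(\eta)$ satisfies
$\pm\theta\,z\cdot\gamma\leq F(\eta\pm\theta\gamma)-F(\eta)+y$. So it is enough to
prove that
\begin{equation}\label{incr}
\|F(\eta+\theta\gamma)-F(\eta)\|_q\leq3\sqrt q\,S.
\end{equation}

For $0\leq r\leq\theta$, put $\eta^r:=\eta+r\gamma$. Its law is obtained from that of
$\eta$ by raising the variance to $1+r^2$ in $k$ directions. The corresponding density
has second moment $(1-r^4)^{-k/2}\leq2$. By the Cauchy--Schwarz inequality,
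$$\big\|\,|Pm(\eta^r)|\,\big\|_{2q}\leq2\big\|\,|Pm(\eta)|\,\big\|_{4q}=2\sqrt k\,S.$$
Given $\eta^r$, the vector $\gamma$ is Gaussian, with mean $rP\eta^r/(1+r^2)$ and
covariance $P/(1+r^2)$. A standard normal variable has $L^q$ norm at most $\sqrt q$.
In particular, $\|\,|P\eta^r|\,\|_{2q}\leq\sqrt{2qk(1+r^2)}$. It follows that
$$\|m(\eta^r)\cdot\gamma\|_q\leq\big\|\,|Pm(\eta^r)|\,\big\|_{2q}
\big(r\sqrt{2qk}+\sqrt q\big)\leq4\sqrt{qk}\,S.$$
Since $\frac d{dr}F(\eta^r)=m(\eta^r)\cdot\gamma$, integration over $[0,\theta]$
gives (\ref{incr}).
\end{proof}

Combining Lemmas \ref{transfer} and \ref{width}, we obtain square-root cancellation.

\begin{lemma}\label{linear}
Let $B_1,\ldots,B_k$ be separated cubes of side $\ell$, and let $\psi_i$ be a mode on
$B_i$. For every $p\geq2$,
$$\Big\|\frac1{\sqrt k}\sum_{i=1}^km\cdot\psi_i\Big\|_p\leq
C\sqrt p\,\Big\|\frac1k\sum_{i=1}^k(m\cdot\psi_i)^2\Big\|_{4p}^{1/2}
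+C\kappa k^3\ell^{d-2}.$$
\end{lemma}

\begin{proof}
If $t\in\{-\pi,0,\pi\}^k$, then $R_{-t}\psi_i=(\cos t_i)\psi_i$, so that
$(R_tm)\cdot\psi_i=(\cos t_i)\,m\cdot\psi_i$. Hence (\ref{YPhi}) holds, with
equality, for
$$Y:=\Big|\frac1{\sqrt k}\sum_im\cdot\psi_i\Big|\qquad\mbox{and}\qquad
\Phi(z,s):=\Big|\frac1{\sqrt k}\sum_is_i\,z\cdot\psi_i\Big|.$$
Apply Lemma \ref{transfer}, and then Lemma \ref{width} with $q=2p$.
\end{proof}

\subsection{Decomposing into separated families}\label{decomp}
Let $n\geq4$ be a power of two, and let $\psi$ be a mode on an interior cube of side
$n\ell$. Divide this cube into $n^d$ cubes of side $\ell$, indexed by
$\{0,\ldots,n-1\}^d$, and sort them by the residue of the index modulo $4$. This
produces $4^d$ separated families, each with $k=(n/4)^d$ members. If $\psi_i$ denotes
the normalized restriction of $\psi$ to the $i$-th member of a family, then
\begin{equation}\label{split}
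\psi=2^{-d}\sum_{\mathrm{families}}\ \frac1{\sqrt k}\sum_{i=1}^k\psi_i.
\end{equation}
By Lemma \ref{linear} and the triangle inequality, there is an absolute constant
$C_0\geq4$ such that
\begin{equation}\label{rec}
X(n\ell,p)\leq C_0\sqrt p\,X(\ell,8p)+C_0\kappa\,n^{3d}\ell^{d-2}.
\end{equation}

\subsection{Finishing the proof of Theorem \ref{thm3}}\label{finish3}

\begin{proof}[Proof of Lemma \ref{mode3}]
Let $n_0$ be the least power of two with $n_0\geq C_0\sqrt p$. For $j\geq0$, put
$$p_j:=8^jp,\qquad n_j:=8^jn_0,\qquad
u_j:=\max_\ell\frac{X(\ell,p_j)}{\kappa\ell}.$$
Since $\kappa\geq1$, each ratio in the last formula is at most $\sqrt\ell$. In
particular, $u_j\leq\sqrt L$. Use this trivial bound for sides smaller than $n_j$,
and (\ref{rec}) with $n=n_j$ for the other sides. We get
$$u_j\leq\frac{C_0\sqrt{p_j}}{n_j}\,u_{j+1}+C_0n_j^8
\leq2^{-j}u_{j+1}+C_08^{8j}n_0^8.$$
The sequence $(u_j)$ is bounded, so iteration yields
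$$u_0\leq C_0n_0^8\sum_{j\geq0}2^{-j(j-1)/2}\,8^{8j}\leq Cp^4.\qedhere$$
\end{proof}

\section{The magnetization in dimension two}\label{sec2}

In this section, $d=2$. The last term of (\ref{rec}) no longer grows with $\ell$, so
nothing absorbs the factor $C_0\sqrt p$. We will apply Lemma \ref{linear} at only one
scale. The sum of squares that it leaves will be expanded into products of
magnetizations of distinct cubes, and these products cancel as well.

\subsection{Estimating products of modes}

\begin{lemma}\label{bilinear}
Let $B_1,\ldots,B_k$ be separated cubes of side $\ell$. Let $B_1',\ldots,B_k'$ be
pairwise disjoint interior cubes of side $\ell$, such that
$\dist_\infty(B_i,B_j')\geq\ell$ for all $i,j$. Let $\psi_i$ and $\psi_i'$ be modes on
$B_i$ and $B_i'$. If $q\geq2$ and $U\geq\max(X(\ell,8q),1)$, then
$$\Big\|\frac1k\sum_{i=1}^k(m\cdot\psi_i)(m\cdot\psi_i')\Big\|_q
\leq Ck^{-1/3}U\big(\sqrt q\,U+\kappa k^3\big).$$
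\end{lemma}

We will use the following case of the contraction principle \cite[Theorem 4.12]{LT}.
If $\mathcal{T}\subset\R^k$ is bounded, $f:\R\to\R$ is Lipschitz with $f(0)=0$, and
$q\geq1$, then
\begin{equation}\label{contr}
\Big\|\sup_{x\in\mathcal{T}}\Big|\sum_is_if(x_i)\Big|\Big\|_q\leq
2\,\mathrm{Lip}(f)\,\Big\|\sup_{x\in\mathcal{T}}\Big|\sum_is_ix_i\Big|\Big\|_q.
\end{equation}

\begin{proof}
Let $\xi_i^\pm:=(\psi_i\pm\psi_i')/\sqrt2$. These vectors are orthonormal,
$\|m\cdot\xi_i^\pm\|_{8q}\leq\sqrt2\,U$, and
$$2(m\cdot\psi_i)(m\cdot\psi_i')=(m\cdot\xi_i^+)^2-(m\cdot\xi_i^-)^2.$$
Put $W:=k^{1/6}U$ and $f(x):=\min(x^2,W^2)$. The function $f$ is even and
$2W$-Lipschitz, and $0\leq x^2-f(x)\leq x^4/W^2$. Replacing one of the squares above
by $f$ thus causes an error of at most $4U^4/W^2=4k^{-1/3}U^2$ in $L^q$. It remains
to estimate
$$Y:=\Big|\frac1k\sum_i\big[f(m\cdot\xi_i^+)-f(m\cdot\xi_i^-)\big]\Big|.$$

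Consider the rotations $R_t$ associated with $B_1,\ldots,B_k$. Every $\varphi_i$
vanishes on every $B_j'$. So, for $t\in\{-\pi,0,\pi\}^k$ and $z=R_tm$, we have
$z\cdot\psi_i=(\cos t_i)\,m\cdot\psi_i$ and $z\cdot\psi_i'=m\cdot\psi_i'$. Hence
$z\cdot\xi_i^\pm$ equals $m\cdot\xi_i^\pm$ if $\cos t_i=1$, and equals
$-m\cdot\xi_i^\mp$ if $\cos t_i=-1$. As $f$ is even, (\ref{YPhi}) holds with equality
for
$$\Phi(z,s):=\Big|\frac1k\sum_is_i\big[f(z\cdot\xi_i^+)-f(z\cdot\xi_i^-)\big]\Big|.$$
Apply Lemma \ref{transfer}, in which $y\leq C\kappa k^3$. Then use (\ref{contr})
conditionally on $\eta$, and Lemma \ref{width} with exponent $2q$. This gives
$$\|Y\|_q\leq\frac{8W}{\sqrt k}\sum_\pm\Big\|\sup_{z\in\partial_yF(\eta)}
\Big|\frac1{\sqrt k}\sum_is_i\,z\cdot\xi_i^\pm\Big|\Big\|_{2q}
\leq\frac{CW}{\sqrt k}\big(\sqrt q\,U+\kappa k^3\big).$$
Since $W/\sqrt k=k^{-1/3}U$, the lemma follows.
\end{proof}

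\subsection{Decomposing a square into scales}

\begin{lemma}\label{square}
Let $D_1,\ldots,D_k$ be separated cubes, and let $\psi_i$ be a mode on $D_i$. If
$q\geq2$ and $U\geq\max(\max_\ell X(\ell,8q),1)$, then
$$\Big\|\frac1k\sum_{i=1}^k(m\cdot\psi_i)^2\Big\|_q
\leq9+C(\log L)\,k^{-1/3}U\big(\sqrt q\,U+\kappa k^3\big).$$
\end{lemma}

\begin{proof}
Write $D_i=x_i+D$, where $D=\{0,\ldots,\ell_0-1\}^2$. Say that two dyadic subcubes of
$D$ with the same side \textit{touch} if their $\dist_\infty$ is at most $1$. For
dyadic $\ell<\ell_0$, let $\mathcal{W}_\ell$ be the set of ordered pairs $(B,B')$ of
dyadic subcubes of side $\ell$ that do not touch, but whose parents do. Then
$$|\mathcal{W}_\ell|\leq36(\ell_0/\ell)^2,\qquad\mbox{and}\qquad
\dist_\infty(B,B')>\ell\ \mbox{ for }(B,B')\in\mathcal{W}_\ell.$$
If two cubes touch then so do their parents, and $D$ touches itself. Hence the sets
$B\times B'$, over all these pairs and all $\ell$, partition
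$\{(x,x')\in D\times D:|x-x'|_\infty\geq2\}$.

For a dyadic subcube $B$ of side $\ell$, the restriction of $\psi_i$ to $x_i+B$ equals
$(\ell/\ell_0)\psi_{i,B}$, where $\psi_{i,B}$ is a mode. Expand $(m\cdot\psi_i)^2$ as a
sum over pairs of sites. There are at most $9\ell_0^2$ pairs at distance at most $1$,
and each contributes at most $\ell_0^{-2}$. Therefore,
$$0\leq\frac1k\sum_{i=1}^k(m\cdot\psi_i)^2\leq9+\sum_\ell\Big(\frac\ell{\ell_0}\Big)^2
\sum_{(B,B')\in\mathcal{W}_\ell}\ \frac1k\sum_{i=1}^k
(m\cdot\psi_{i,B})(m\cdot\psi_{i,B'}).$$
Fix a pair $(B,B')$. Because the cubes $3D_i$ are disjoint, $B_i:=x_i+B$ and
$B_i':=x_i+B'$ satisfy the assumptions of Lemma \ref{bilinear}. Apply that lemma to
each pair, and note that $\ell$ takes at most $\log_2L$ values.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm2}}

\begin{proof}[Proof of Lemma \ref{mode2}]
Define
$$u(p):=\max\Big(1,\ \kappa^{-1}\max_\ell X(\ell,p)\Big),$$
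so that $1\leq u(p)\leq L$. We claim that, for every $p\geq2$,
\begin{equation}\label{boot}
u(p)\leq Cp^{3/4}(\log L)^{1/2}\,u(32p)^{23/24}.
\end{equation}

Write $\bar u:=u(32p)$. Let $n$ be the least power of two with $n\geq4\bar u^{1/8}$,
and let $k:=(n/4)^2$. Then $\bar u^{1/4}\leq k\leq4\bar u^{1/4}$. Take any mode $\psi$
on an interior cube. If the side of this cube is smaller than $n$, then
$|m\cdot\psi|\leq n\leq8\bar u^{1/8}$.

Otherwise, decompose $\psi$ as in (\ref{split}). Apply Lemma \ref{square} to each of
the $16$ families, with $q=4p$ and $U=\kappa\bar u$. Since
$k^{-1/3}\leq\bar u^{-1/12}$ and $k^3\leq64\bar u^{3/4}$, it gives
$$\Big\|\frac1k\sum_{i=1}^k(m\cdot\psi_i)^2\Big\|_{4p}
\leq C\sqrt p\,(\log L)\,\kappa^2\bar u^{23/12}.$$
By Lemma \ref{linear},
$$\|m\cdot\psi\|_p\leq Cp^{3/4}(\log L)^{1/2}\kappa\,\bar u^{23/24}
+C\kappa\,\bar u^{3/4}.$$
The two cases together prove (\ref{boot}).

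Take logarithms in (\ref{boot}) and iterate. The remainder after $j$ steps is at most
$(23/24)^j\log L$, which tends to zero. Hence
\begin{align*}
\log u(p)&\leq\sum_{j\geq0}\Big(\frac{23}{24}\Big)^j
\log\Big(C(32^jp)^{3/4}(\log L)^{1/2}\Big)\\
&\leq C+18\log p+12\log\log L.\qedhere
\end{align*}
\end{proof}

\begin{remark}\label{remext}
The constants in Theorems \ref{thm3} and \ref{thm2} do not depend on $\beta$. As
$\beta\to\infty$, the convex functions $(\beta\eps)^{-1}\log Z$ converge to
$-\eps^{-1}\min H$. At each point where the limit is differentiable, the minimizer of
$H$ is unique, and the gradients $\langle\sigma\rangle$ converge to it. This covers
almost every $\eta$, so both theorems hold for the ground state.

They also hold for the quantum Heisenberg model of any spin $S$, where $N=3$ and
$\sigma_x$ is the vector of spin operators divided by $S$. In the proof of Lemma
\ref{isreg}, the change of variables becomes a unitary conjugation, and Jensen's
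inequality becomes the Peierls--Bogoliubov inequality
$\log\operatorname{Tr}\mathrm{e}^{A+B}\geq\log\operatorname{Tr}\mathrm{e}^{A}
+\operatorname{Tr}(B\mathrm{e}^A)/\operatorname{Tr}\mathrm{e}^A$ for Hermitian $A,B$.
The second derivative of $\sigma_x\cdot r_\theta\sigma_{x'}$ has operator norm at most
$2$. So Definition \ref{defreg} is satisfied with $2\kappa$ in place of $\kappa$, and
the rest of the argument is unchanged.
\end{remark}

\section{Correlations, uniform fields and boundary conditions}\label{seccor}

We start with an elementary lower bound. If $|h_x|\leq1$ for all $x$, then
\begin{equation}\label{varlow}
\E\Var(M_Q)\geq cL^d.
\end{equation}
To see this, choose a set of at least $L^d/(2d+1)$ pairwise non-adjacent sites of $Q$,
and condition on all the other spins. The chosen spins become independent. The law of
each of them has density at least $\exp\{-2\beta(2d+1+\eps|\eta_x|)\}$ with respect to
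the uniform measure, under which $\sigma_x\cdot e_1$ has variance $1/N$. Summing the
conditional variances gives (\ref{varlow}).

\subsection{Proof of Corollary \ref{corcorr}}
Gaussian integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{SS}
\beta\eps\,\E\Var(M_Q)=\E\Big[\langle M_Q\rangle\sum_{x\in Q}\eta_x\cdot e_1\Big]
\leq L^{d/2}\|\langle M_Q\rangle\|_2.
\end{equation}
This is the inequality of Schwartz and Soffer \cite{SS}. Combined with (\ref{varlow}),
it yields the lower bound on $\E[\langle M_Q\rangle^2]$. Combined with Theorems
\ref{thm3} and \ref{thm2}, it yields the bound on the susceptibility, and also
$$\E\langle M_Q^2\rangle=\E\big[\langle M_Q\rangle^2\big]+\E\Var(M_Q)
\leq C(1+\beta^{-1})\kappa^2\Delta_d(L)^2.$$
The sum of the correlations over $Q\times Q$ is the sum of $N$ such terms, one for each
coordinate of the spins. \qed

\subsection{Proof of Corollary \ref{corfield}}
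Let $\Lambda$ be a cube of side $L$, let $\ell\in[2,L]$ be an integer, and let
$h_x=he_1$ with $|h|\leq\kappa^{-1}\ell^{-d/2}$. Every cube of side $\ell$ in $\Lambda$
satisfies (\ref{smallh}). Cover $\Lambda$ by at most $(2L/\ell)^d$ such cubes, and use
weights $a_x\in\{0,1\}$ to count each site once. Theorems \ref{thm3} and \ref{thm2} give
\begin{equation}\label{tile}
L^{-d}\,\E|\langle M_\Lambda\rangle|\leq C\kappa\,\ell^{-d}\Delta_d(\ell).
\end{equation}
The choice $\ell=\lfloor(\kappa h)^{-2/d}\rfloor$ proves the upper bounds.

For free or periodic boundary conditions, $\E\langle M_\Lambda\rangle$ vanishes at $h=0$
by symmetry. Its derivative in $h$ is $\beta\,\E\Var(M_\Lambda)$, so the lower bound
follows from (\ref{varlow}). \qed

\subsection{Proof of Corollary \ref{corunif}}
Let $\Pi^\tau(h)$ be the value of $\beta^{-1}\log Z$ with boundary condition $\tau$ and
uniform field $he_1$. It is convex in $h$, with derivative
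$\langle M_\Lambda\rangle^\tau_h$, and
$|\Pi^\tau-\Pi^{\mathrm{free}}|\leq2dL^{d-1}$. For $h>0$ and every $\tau$, we deduce that
$$\langle M_\Lambda\rangle_0^\tau\leq\frac{\Pi^\tau(h)-\Pi^\tau(0)}h
\leq\langle M_\Lambda\rangle_h^{\mathrm{free}}+\frac{4dL^{d-1}}h.$$
Using $-h$ gives the corresponding bound from below. Take $\ell:=\lceil\sqrt L\rceil$ and
$h:=\kappa^{-1}\ell^{-d/2}$. By (\ref{tile}),
$$\E\Big[\sup_\tau L^{-d}|\langle M_\Lambda\rangle_0^\tau|\Big]
\leq C\kappa\,\ell^{-d}\Delta_d(\ell)+C\kappa\,\ell^{d/2}/L,$$
which is the desired estimate in both dimensions. \qed

\section{Open problems}\label{secopen}

\begin{enumerate}
\item For $d=2$, is the susceptibility bounded, and do correlations decay
exponentially? We have not optimized the power of $\log L$, but the sum over scales in
Lemma \ref{square} prevents our argument from removing it.
\item For $d=3$, can the exponent $5/2$ be lowered? The one-loop value
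$\alpha=\pi^2/9$ suggests that it can, though only slightly when $N=2$.
\item Do Theorems \ref{thm3} and \ref{thm2} remain true when the boundary condition
depends on the field? Corollary \ref{corunif} gives half of the Imry--Ma exponent in
that case.
\end{enumerate}

Lemmas \ref{transfer} and \ref{packing} use only that the $\eta_x$ are independent and
rotation invariant, with finite moments. For $h=0$, the Gaussian law enters the proofs
of the two theorems through Lemma \ref{width} alone. A replacement for that lemma would
extend them to other isotropic fields, such as fields of fixed length.

\end{document}
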